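\documentclass[12pt]{amsart}
\usepackage{a4wide,amssymb,amsmath}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\GG}{\mathcal G}
\newcommand{\CC}{\mathcal C}
\newcommand{\BB}{\mathcal B}
\newcommand{\HH}{\mathcal H}
\newcommand{\XX}{\mathcal X}
\newcommand{\Sob}{\mathcal S}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fj}{\mathfrak j}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fB}{\mathfrak B}
\newcommand{\eps}{\epsilon}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ind}{Ind}
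\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Limit multiplicities]{Limit multiplicities for non-uniform congruence lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the limit multiplicity property for every sequence of irreducible non-uniform congruence lattices in a semisimple Lie group whose covolumes tend to infinity. This settles the non-uniform case of a conjecture of Finis and Lapid. The lattices need not be commensurable, their level structure is arbitrary, and nothing is assumed about $L$-functions. In $\SL(n,\R)$, $n\ge3$, the result covers all non-uniform lattices. The main step is a descent in the Bruhat--Tits buildings. It splits the regular representation into pieces whose Eisenstein series involve few Dirichlet characters. On each piece the non-cuspidal spectrum is then bounded by amplification.
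\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\GG$ be a connected linear semisimple Lie group without compact factors, with center $\mathcal Z$ and unitary dual $\Pi(\GG)$. Fix a Haar measure. A lattice $\Gamma\subset\GG$ defines the measure
\[
\mu_\Gamma=\frac1{\vol(\Gamma\backslash\GG)}\sum_{\pi\in\Pi(\GG)}\dim\Hom_\GG(\pi,L^2(\Gamma\backslash\GG))\,\delta_\pi .
\]
Write $\hat h(\pi)=\tr\pi(h)$ for $h\in C_c^\infty(\GG)$. For a subgroup $\Theta\subset\mathcal Z$ let $\mu_{\mathrm{pl},\Theta}$ be the Plancherel measure of $\GG/\Theta$, normalized by $\mu_{\mathrm{pl},\Theta}(\hat h)=\sum_{z\in\Theta}h(z)$. A sequence of lattices $\Gamma_n$ with $\Gamma_n\cap\mathcal Z=\Theta$ has the \emph{limit multiplicity property} if
\begin{enumerate}
\item $\mu_{\Gamma_n}(A)\to\mu_{\mathrm{pl},\Theta}(A)$ for each bounded subset $A$ of the tempered dual whose boundary has Plancherel measure zero, and
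\item $\mu_{\Gamma_n}(A)\to0$ for each bounded set $A$ of non-tempered representations.
\end{enumerate}
Here bounded means relatively quasi-compact.

For uniform lattices the question is essentially geometric. Normal towers were treated by DeGeorge--Wallach \cite{DW} and Delorme \cite{Del}. By \cite{ABB}, a uniformly discrete sequence has the property as soon as the quotients converge to $\GG$ in the sense of Benjamini and Schramm. Such convergence is now known very generally \cite{ABB,Lev,Fra,FHR}.

For non-uniform lattices one must also show that the continuous spectrum takes no share of the Plancherel measure. Earlier results concern single representations \cite{Sav} or groups of $\Q$-rank one \cite{DH}. Finis, Lapid and M\"uller \cite{FLM} solved the problem for the principal congruence subgroups of $\GL(n)$ and $\SL(n)$. For other groups they reduced it to two hypotheses on intertwining operators, (TWN) and (BD). Finis and Lapid extended this reduction to all congruence subgroups of a fixed arithmetic lattice \cite{FL1}, and verified the hypotheses in many cases \cite{FL2,FL3}. Glazer, Lapid, Mao and Shusterman \cite{GLMS} have recently proved the local hypothesis (BD) in general. The global hypothesis (TWN) concerns automorphic $L$-functions and is open. For non-commensurable families, Matz \cite{Mat} treated the groups $\SL(2,\fo_F)$ with varying $F$, following work of Raimbault \cite{Rai}.

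Finis and Lapid conjectured that the property holds for arbitrary sequences of irreducible congruence lattices \cite[\S1]{FL1}. We prove this in the non-uniform case. An irreducible non-uniform lattice is a \emph{congruence lattice} if it contains the image of a congruence subgroup of $G(\Q)$ under a finite covering $G(\R)\to\GG$, where $G$ is a simply connected group over $\Q$. The group $G$ is then $\Q$-simple and isotropic. It is allowed to vary with the lattice.

\begin{theorem}\label{main}
Let $\Gamma_n$ be irreducible non-uniform congruence lattices in $\GG$ with $\Gamma_n\cap\mathcal Z=\Theta$ and $\vol(\Gamma_n\backslash\GG)\to\infty$. Then $(\Gamma_n)$ has the limit multiplicity property. The same is true if only the cuspidal spectrum is counted.
\end{theorem}

Suppose that $\GG$ has real rank at least two and that $G(\R)$ is not topologically simply connected. Then every irreducible lattice is arithmetic by Margulis's theorem, and the congruence kernel of an isotropic $\Q$-simple form is trivial \cite{Rag,PR}. So we obtain a statement with no arithmetic hypothesis.

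\begin{corollary}
For such $\GG$, Theorem \ref{main} holds for arbitrary irreducible non-uniform lattices. This applies to $\SL(n,\R)$ for $n\ge3$, to $\Sp(2n,\R)$ for $n\ge2$, and to all split or Hermitian groups of real rank at least two.
\end{corollary}

The proof uses neither intertwining operators nor Arthur's trace formula. Its starting point is an observation of Lindenstrauss and Venkatesh \cite{LV}: one coordinate of the Satake parameter of an Eisenstein series at $p$ is $\chi(p)p^\lambda$, for a Dirichlet character $\chi$. For a given $\chi$ this can be detected by an amplifier in the sense of \cite{IS}. The amplifier saves a small power of the level, but the number of characters can be a much larger power.

We remove this obstacle in \S\ref{descent}. The space $L^2(\Gamma\backslash\GG)$ is decomposed into representations induced from other lattices, each of which sees only boundedly many characters at each prime. The procedure is related to the descent to minimal $K$-types of Moy and Prasad \cite{MP} and to Kempf's canonical destabilizing direction. It follows the gradient of a convex function on the building and works in every residual characteristic.

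In \S\S\ref{thin}--\ref{geometric} we estimate the kernel of a test function on each piece, uniformly in all the data. The continuous and residual spectra are bounded in \S\ref{spectral}. Residual forms may have most of their mass far out in the cusps. We count them as eigenvectors of a non-self-adjoint operator, in the spirit of Lax--Phillips \cite{LP} and of the escape functions of \cite{FS}.

The method does not prove (TWN). It gives a power saving on each piece (Theorem \ref{types}), but we make no claim about the rate of convergence in Theorem \ref{main}. Non-congruence lattices are not treated.

\section{Reduction to types}\label{reduction}

\subsection{Notation}
By passing to a finite cover we may assume that $\GG=G(\R)$. Let $d=\dim\GG$. The letters $C$ and $\delta$ denote large and small positive constants, which may change from line to line. These, and all implied constants, depend only on $\GG$ unless indicated otherwise. In particular they do not depend on the $\Q$-form $G$.

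The group $G$ is obtained by restriction of scalars from an absolutely simple group over a number field $F$. Let $\fg$ be its Lie algebra over $\Q$, with Killing form $B$, and let $\fg_p=\bigoplus_{v\mid p}\fg_v$ be the completion at $p$.

Let $\BB_p$ be the building of $G(\Q_p)$. By \cite{Lan} there is a $G^{\ad}(\Q_p)$-equivariant injection $x\mapsto\abs{\cdot}_x$ of $\BB_p$ into the set of norms on $\fg_p$ that are maxima of $F_v$-norms on the $\fg_v$, with the following property. For each apartment there is a basis of weight vectors that is orthogonal for all its points, and the logarithms of the norms of these vectors are affine functions, with linear parts given by the weights. We scale the metric so that $\abs{\cdot}_y\le p^{\dist(x,y)}\abs{\cdot}_x$, and write $\norm{\cdot}_x$ for operator norms.

Fix a large constant $p_0$. For $p\ge p_0$ all tori in $G$ over $\Q_p$ are tame, and we take the Moy--Prasad norms \cite{MP}. They are self-dual for $B$ and satisfy $\abs{[Z,Z']}_x\le\abs Z_x\abs{Z'}_x$. The point $x$ is hyperspecial exactly when the non-zero values of $\abs{\cdot}_x$ lie in $p^\Z$. For $p<p_0$ only finitely many groups over $\Q_p$ occur, and self-duality and the bracket inequality hold up to a bounded factor.

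A cocharacter $a$ of $G$ defines a parabolic subgroup $P(a)=M(a)U(a)$ and an element $H_a=da(1)$ of the Lie algebra. We call $a$ \emph{small} if its weights on $\fg$ are bounded by a fixed constant. The constant is chosen so that every parabolic subgroup with a Levi factor, over $\Q$ or $\Q_p$, arises from a small cocharacter. We say that $a$ \emph{passes through} $x\in\BB_p$ if it lies in a maximal split torus whose apartment contains $x$. Every $a$ has a $U(a)(\Q_p)$-conjugate through $x$.

\subsection{Types}
Let $\CC\subset\GG$ be the preimage of $G^{\ad}(\Q)$. It contains all lattices commensurable with $G(\Z)$ \cite{Bor}. Let $\hat\CC$ be its completion for the topology in which the congruence subgroups of $G(\Q)$ form a base at the identity. By strong approximation, $\hat\CC$ contains $G(\A_f)$ as an open normal subgroup. It acts on this subgroup and on the buildings through $G^{\ad}(\A_f)$. The congruence lattices in $\CC$ are the groups $\Gamma_J=\CC\cap J$, for $J\subset\hat\CC$ compact and open.

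Let $\rho$ be a smooth unitary representation of $J$ on a finite-dimensional space $V_\rho$. Let $\HH(J,\rho)$ be the space of square-integrable functions
\[
\varphi:\CC\backslash(\GG\times\hat\CC)\to V_\rho,\qquad\varphi(gj)=\rho(j)^{-1}\varphi(g),\quad j\in J.
\]
Restriction to $\GG$ identifies it with $\Ind_{\Gamma_J}^\GG\rho$. Restriction to $G(\A)$ embeds it in the space $L^2(G(\Q)\backslash G(\A))\otimes V_\rho$, isometrically up to a scalar. So it has a cuspidal, a residual and a continuous part. Put
\[
\vol(J,\rho)=\vol(\Gamma_J\backslash\GG)\dim\rho,\qquad
I(J,\rho;h)=\vol(\Gamma_J\backslash\GG)\sum_{z\in\mathcal Z\cap J}\tr\rho(z)\,h(z).
\]
The space $\HH$, its three parts, $\vol$ and $I$ are additive in $\rho$. They do not change when $(J,\rho)$ is replaced by $(J',\Ind_J^{J'}\rho)$. We say that a pair \emph{decomposes} into finitely many others if these are obtained from it by such replacements, in either direction, and by splitting direct sums.

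\begin{definition}
A \emph{type} is a pair $\theta=(J_x,\rho)$ with $\rho$ irreducible. Here $x=(x_p)\in\prod\BB_p$, the point $x_p$ is the vertex fixed by $G(\Z_p)$ for almost all $p$, and $J_x$ is the stabilizer of $x$ in $\hat\CC$.
\end{definition}

This use of the word is looser than that of Bushnell and Kutzko. By the Bruhat--Tits fixed point theorem every pair decomposes into types.

Fix a type. Let $J_p$ be the stabilizer of $x_p$ in $G(\Q_p)$. Let $\Delta$ be the product of the primes $p$ such that $p<p_0$ or $x_p$ is not hyperspecial. Put
\[
\Lambda=\{Z\in\fg:\norm{\ad Z}_{x_p}\le1\text{ for all }p\}.
\]
This is a Lie ring and an $\fo_F$-lattice on which $B$ is integral. The discriminants of $\Lambda$ and of $F$ are $O(\Delta^C)$. For a suitable fixed integer $m_0$ we have $\exp(m_0Z)\in\Gamma_{J_x}$ for all nilpotent $Z\in\Lambda$, and $J_p(n)=\exp(m_0p^n\Lambda_p)$ is a normal subgroup of $J_x$ for $n\ge1$. Put $J_p(0)=J_p$. Let $n_p$ be the least $n$ such that $\rho$ is trivial on $J_p(n)$. Set
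\[
N=\prod_pp^{n_p},\qquad S=\{p:p\mid\Delta N\},\qquad Q=Q(\theta)=Q_0\Delta N.
\]
The large constant $Q_0$ only serves to avoid exceptions for small values of $\Delta N$.

Finally, let $\XX_p(\theta)$ be the set of characters $\chi$ of $\Z_p^\times$ with the following property. There are a small cocharacter $a$ through $x_p$ and a non-zero $v\in V_\rho$ fixed by $U(a)\cap J_p$, such that $\rho(a(t))v=\chi(t)v$ for $t\in\Z_p^\times$. For $p\notin S$ only the trivial character occurs.

\subsection{Proof of the main theorem}
The next two results are proved in \S\ref{descent} and in \S\S\ref{thin}--\ref{spectral}, respectively.

\begin{proposition}\label{decomp}
There is a constant $C_0$ such that every pair decomposes into types $\theta$ with $\abs{\XX_p(\theta)}\le C_0$ for all $p$.
\end{proposition}

We call such types \emph{reduced}.

\begin{theorem}\label{types}
Let $\theta$ be a reduced type and $h\in C_c^\infty(\GG)$. The traces of $h$ on the discrete and on the cuspidal part of $\HH(\theta)$ are both equal to
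\[
I(\theta;h)+O_h\bigl(\vol(\theta)Q(\theta)^{-\delta}\bigr).
\]
\end{theorem}

\begin{lemma}\label{small}
Let $\Gamma_J$ range over congruence lattices with covolume tending to infinity, and decompose each $(J,1)$ into types $\theta_i$. For every fixed $Q_1$ we have
\[
\sum_{Q(\theta_i)\le Q_1}\vol(\theta_i)=o(\vol(\Gamma_J\backslash\GG)).
\]
\end{lemma}

\begin{proof}
If the sum is non-empty then $G$ is unramified outside $S_1=\{p\le Q_1\}$. This leaves finitely many $G$ (cf.~\cite{BP}), so we may fix $G$. Normalize the Haar measures so that hyperspecial subgroups have volume one for $p\notin S_1$. No compact subgroup of $G(\Q_p)$ then has larger volume. For $J'$ compact and open write $J'_1=J'\cap G(\A_f)$. The product $\vol(J')\vol(\Gamma_{J'}\backslash\GG)$ does not depend on $J'$.

Up to conjugacy there are finitely many pairs consisting of a parahoric subgroup of $G(\Q_{S_1})$ and an irreducible representation of it with $N\le Q_1$. Choose a representation $\pi$ of $G(\Q_{S_1})$ of finite length that contains all of them, and whose class is invariant under $G^{\ad}(\Q_{S_1})$. Inflate it to $G(\A_f)$. By Mackey's formula the additive quantity
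\[
\ell(J',\rho)=\dim\Hom_{J'_1}(\rho,\pi)/[J':J'_1]
\]
is unchanged by induction. If $Q(\theta_i)\le Q_1$ then $\ell(\theta_i)\gg\vol(\theta_i)$, because the constituents of $\rho$ on $\prod J_p$ have bounded dimension and $\prod\vol(J_p)\gg1$. So the sum in question is $O(\ell(J,1))$.

The character $\Theta_\pi$ is locally integrable \cite{HC}, and
\[
\frac{\ell(J,1)}{\vol(\Gamma_J\backslash\GG)}\ll\vol(J_1)\dim\pi^{J_1}=\int_{J_1}\Theta_\pi(k_{S_1})\,dk .
\]
After conjugation, $J_1$ lies in the product of a fixed compact subset of $G(\Q_{S_1})$ and a group of volume at most one. Since $\vol(J_1)\le\vol(J)\to0$, the integral tends to zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Decompose $L^2(\Gamma_n\backslash\GG)$ by Proposition \ref{decomp} and apply Theorem \ref{types} to each summand. By Lemma \ref{small} and the additivity of $I$ we get
\[
\mu_{\Gamma_n}(\hat h)\to\sum_{z\in\Theta}h(z),\qquad h\in C_c^\infty(\GG),
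\]
and likewise for the cuspidal spectrum. By Sauvageot's density principle \cite{Sau}, this convergence for measures on $\Pi(\GG/\Theta)$ implies conditions (1) and (2). See \cite[\S2]{FLM}, and \cite[\S2]{FL1} for non-trivial $\Theta$.
\end{proof}

\section{Descent in the building}\label{descent}

We prove Proposition \ref{decomp} one prime $p\in S$ at a time, moving only the component $x_p$. Such a move replaces the constituents of $\rho$ at another prime $p'$ by conjugates under the stabilizer of $x_{p'}$, so it does not enlarge $\XX_{p'}$. In this section we write $x$ for $x_p$.

\subsection{Balanced types}
Fix $e>0$ as follows. For $p\ge p_0$ it is a small constant depending only on $d$, chosen before $p_0$. For $p<p_0$ it is a large constant. Put
\[
\fk_x=\{Z\in\fg_p:\abs Z_x\le p^{-e}\},\qquad K_x=\exp(\tfrac12\fk_x).
\]
The group $K_x$ is normal in $J_x$ and fixes pointwise the closed ball $\BB(x)$ of radius $e/2$ around $x$. Let $\psi$ be a character of $\Q_p$ with kernel $p\Z_p$, and let $\fk_x^*$ be the annihilator of $\fk_x$ under $\psi\circ B$. Our choice of $e$ gives
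\begin{equation}\label{noise}
\abs Y_y\le p^{2e},\quad\norm{\ad Y}_y\le p^{3e}\qquad(Y\in\fk_x^*,\ y\in\BB(x)).
\end{equation}

We use the orbit method in the following form (\cite{GS} for $p\ge p_0$, \cite{BoS} for $p<p_0$). To each irreducible representation $\tau$ of $K_x$ there corresponds a $K_x$-orbit $\mathcal O\subset\fg_p/\fk_x^*$ such that $\tr\tau(\exp Z)$, as a function of $Z\in\fk_x$, is a positive multiple of $\sum_{X\in\mathcal O}\psi(B(X,Z))$. For odd $p$ the correspondence is bijective. For $p\ge p_0$ the same holds for the pro-unipotent radical of a parahoric subgroup.

For a representation $\rho$ of a group containing $K_x$, let $\supp_x\rho\subset\fg_p$ be the union of the orbits of its $K_x$-types. If the group also contains $K_y$, then restriction of the character to $\exp(\fk_x\cap\fk_y)$ gives
\begin{equation}\label{supp}
\supp_x\rho+\fk_y^*=\supp_y\rho+\fk_x^*.
\end{equation}
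The support of a type is a single $J_x$-orbit of cosets.

For $X\in\fg_p$ define
\[
M_j(X,y)=\max_{0\le i\le j}p^{3e(j-i)}\norm{\wedge^i\ad X}_y,\qquad f(X,y)=\sum_{j=1}^d\log_pM_j(X,y)\ge0 .
\]
Define $M_j(X)\le M_j(X,y)$ and $f(X)$ in the same way, with spectral radii in place of norms. On each apartment, $f(X,\cdot)$ is a maximum of finitely many affine functions whose linear parts lie in a fixed finite set. In particular it is convex. Also $f(X+Y,y)=f(X,y)$ if $\norm{\ad Y}_y\le p^{3e}$.

We say that a regular semisimple $X$ is \emph{balanced} at $y$ if $f(X,y)\le f(X)+c$. Here $c=0$ for $p\ge p_0$, and $c$ is a large constant for $p<p_0$. Every regular semisimple $X$ is balanced somewhere. For $p\ge p_0$, take a Galois-fixed point in the apartment of its centralizer over a tame splitting field. This point lies in $\BB_p$ \cite{Pra}, and $\ad X$ is diagonal in a basis orthogonal at it. For $p<p_0$, use the finiteness of the number of conjugacy classes of maximal tori.

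A type is \emph{balanced} if there are $X\in\supp_x\rho$ and $X_0$ balanced at $x$ with $\abs{X-X_0}_x\le p^{2e}$.

\begin{lemma}
Every type decomposes into balanced types.
\end{lemma}

\begin{proof}
Take a regular semisimple $X\in\supp_x\rho$. Among the points of $\BB(x)$ at which $f(X,\cdot)$ is least, let $y$ be the one nearest to $x$. It is unique by convexity. By \eqref{noise}, the restriction of $f(X,\cdot)$ to $\BB(x)$ depends only on $X+\fk_x^*$. So the stabilizer of this coset in $J_x$ fixes $y$, and so does the stabilizer of its $K_x$-orbit. By Clifford theory, $\rho$ is induced from an irreducible representation $\rho_1$ of $J_x\cap J_y$ with $X\in\supp_x\rho_1$.

Thus our type decomposes into the types $(J_y,\rho')$, where $\rho'$ runs over the constituents of $\Ind^{J_y}\rho_1$. Each $\rho'$ contains $\rho_1$. By \eqref{supp}, $\supp_y\rho'$ contains an element $X'\in X+\fk_x^*$. We have $\abs{X'-X}_y\le p^{2e}$ and $f(X',y)=f(X,y)$.

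If $X$ is balanced at some point of $\BB(x)$, then it is balanced at $y$ and we are done. Otherwise choose an apartment containing $x$ and a point where $X$ is balanced. Let $z$ be the nearest such point in this apartment. Hoffman's bound for systems of linear inequalities, whose constant depends only on the linear parts, gives
\[
e/2<\dist(x,z)\ll f(X,x)-f(X,z).
\]
Convexity along the segment from $x$ to $z$ shows that $f(X',y)\le f(X,x)-\delta$. Now $f(X,x)$ is a non-negative invariant of the type. So the process ends after finitely many repetitions.
\end{proof}

Let $X_0$ be balanced at $x$ and put $A=\ad X_0$. Let $z\in\bar\Q_p$ satisfy $\abs z\ge p^{3e}$, and suppose that no eigenvalue of $A$ has absolute value $\abs z$. Since $M_j(X_0,x)\le p^cM_j(X_0)$ for all $j$, Cramer's rule gives
\begin{equation}\label{resolvent}
\norm{(z-A)^{-1}}_x=\frac{\norm{\wedge^{d-1}(z-A)}_x}{\abs{\det(z-A)}}\le\frac{p^c}{\abs z}.
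\end{equation}
Suppose that the annulus $R_1<\abs z<R_2$, with $R_1\ge p^{3e}$, contains no eigenvalue. Let $\pr$ be the spectral projector for the eigenvalues of absolute value at most $R_1$. On the annulus we have
\[
(z-A)^{-1}=\sum_{n\ge0}A^n\pr\,z^{-n-1}-\sum_{n\ge1}A^{-n}(1-\pr)z^{n-1}.
\]
The Cauchy inequalities therefore give
\begin{equation}\label{projector}
\norm{\pr}_x\le p^c,\qquad\norm{A\pr}_x\le p^cR_1,\qquad\norm{A^{-1}(1-\pr)}_x\le p^c/R_2 .
\end{equation}

\subsection{Small primes}

\begin{lemma}
If $p<p_0$ and $\theta$ is balanced, then $\abs{\XX_p(\theta)}\ll1$.
\end{lemma}

\begin{proof}
Let $\chi\in\XX_p(\theta)$ belong to the cocharacter $a$, and let $\fp=\fm+\fu$ be the Lie algebra of $P(a)$. Apply the character formula on $\exp((\Q_pH_a+\fu)\cap\fk_x)$. We find $X\in\supp_x\rho$ such that $\psi(B(X,\cdot))$ is trivial on $\fu\cap\fk_x$ and
\[
\chi(\exp t)=\psi(tB(X,H_a))
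\]
for $t$ in a fixed neighborhood of $0$. Changing $X$ within its coset, we may assume that $X\in\fu^\perp=\fp$. Let $X^\natural$ be a conjugate of the semisimple part of $X$ in a fixed Cartan subalgebra over $\bar\Q_p$. Then $B(X,H_a)=B(X^\natural,H)$ with $H$ in a fixed finite set. So it suffices to show that $X^\natural$ is at bounded distance from the Weyl orbit of $X_0^\natural$.

After conjugation by $J_x$ we have $X=X_0+Y$ with $\abs Y_x\le p^{2e}$. Let $C_1$ be a large constant. Choose a bounded $R_1$ such that \eqref{projector} applies with $R_2=C_1R_1$. The image $\fg'$ of $\pr$ is a reductive subalgebra of maximal rank containing $X_0$. Conjugation by $\exp(A^{-1}(1-\pr)Y)$ keeps $Y$ bounded and multiplies the norm of $(1-\pr)Y$ by $O(1/C_1)$. Iterating, we conjugate $X$ to $X_0+Y'$ with $Y'\in\fg'$ bounded.

By \eqref{projector}, both $X_0$ and $X_0+Y'$ have bounded eigenvalues on $\fg'$. So, in a Cartan subalgebra of $\fg'$, their semisimple parts are at bounded distance from their central components. These components differ by the central component of $Y'$, which is an average of Weyl conjugates of the bounded element $Y'^\natural$.
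\end{proof}

\subsection{Large primes}
The preceding argument loses a power of $p$, which we can afford only for finitely many primes. For the others we imitate Harish-Chandra theory. We need an elementary fact (compare \cite{CMO}). Write $e_U$ for the projector onto the invariants of a compact group $U$.

\begin{lemma}\label{iwahori}
Let $K=UM\bar U$ be a profinite group, with closed subgroups $U$, $\bar U$ normalized by $M$. Consider the irreducible representations $\tau$ with $\tau^U\ne0$ and $\tau^{\bar U}\ne0$. Then $e_Ue_{\bar U}\neq0$ on each of them, and the $M$-modules $\tau^U$ are irreducible and pairwise non-isomorphic.
\end{lemma}

\begin{proof}
Pass to a finite quotient. The space $e_U\C[K]e_{\bar U}=\C[M]e_Ue_{\bar U}$ maps onto $\bigoplus_\tau\Hom(\tau^{\bar U},\tau^U)$, and $e_Ue_{\bar U}$ commutes with $M$. Hence $e_Ue_{\bar U}$ induces isomorphisms $\tau^{\bar U}\to\tau^U$, and $\C[M]$ maps onto $\bigoplus_\tau\End(\tau^U)$.
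\end{proof}

The next lemma completes the proof of Proposition \ref{decomp}.

\begin{lemma}
If $p\ge p_0$, a balanced type decomposes into types with $\abs{\XX_p}\ll1$.
\end{lemma}

\begin{proof}
\emph{Step 1: a last move.} Let $C_1\ge3$ be large in terms of $d$. By the pigeonhole principle there is $\sigma$ with $3e\le\sigma\le3eC_1^{2d}$ such that $\log_p\abs{\cdot}_x$ takes no value of modulus in $(\sigma,C_1\sigma]$. We take $e$ so small that $\sigma$ is small, and in particular $\sigma<1/4d$. The affine roots of modulus at most $\sigma$ at $x$ then vanish at a common point within distance $O(\sigma)$ of $x$, and the other affine roots keep their signs there. Let $y$ be the barycenter of the facet of that point. Its parahoric Lie algebra and the pro-nilpotent radical are
\[
\fj=\{\abs Z_x\le p^\sigma\}=\{\abs Z_x\le p^{3\sigma}\},\qquad\fk=\{\abs Z_x<p^{-\sigma}\}.
\]
Thus $J_x\subset J_y$, and we induce to $J_y$ and decompose. Let $\rho$ now denote one of the constituents, let $J$ be the stabilizer of $y$ in $G(\Q_p)$, and put $K=\exp\fk\subset K_x$. The orbits of $K$-types are unions of cosets of $\fj$. Every $K$-type $\tau$ of $\rho$ is $J_y$-conjugate to one whose orbit contains $X_0$.

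For $X\in\fg_p$ let $\pr_X$ be the spectral projector of $\ad X$ for the eigenvalues of absolute value at most $1$. It is a polynomial in $\ad X$ with constant term $1$, and it commutes with $\ad Z$ for all $Z$ in its image. No eigenvalue has absolute value in $(1,p^{1/d})$. For $X\in X_0+\fj$, the Neumann series shows that \eqref{resolvent} holds for $\ad X$ on $p^\sigma<\abs z<p^{1/d}$, and that the two resolvents differ there by at most $p^\sigma/\abs z^2$. Hence
\[
\norm{\pr_X}_x\le1,\qquad\norm{(\ad X)\pr_X}_x\le p^\sigma,\qquad\norm{\pr_X-\pr_{X_0}}_x\le p^{\sigma-1/d}.
\]
Since $K$ acts trivially on $\fj/\fk$, we conclude the following for every $K$-type $\tau$ of $\rho$ and every $X$ in its orbit.
\begin{enumerate}
\item[(a)] $\pr_X$ preserves $\fj$ and $\fk$, and $[X,\pr_X\fj]\subset\fj$.
\item[(b)] The induced projector $\pr_\tau$ of $\fj/\fk$ does not depend on $X$.
\end{enumerate}

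Let $a$ be a small cocharacter through $y$, with Lie algebras $\fp=\fm+\fu$. Denote reductions to $\fj/\fk$ by bars. Suppose that $\tau$ has $U(a)\cap K$-invariants, that is, that its orbit contains some $X\in\fp$. Then:
\begin{enumerate}
\item[(c)] $\pr_\tau$ preserves $\bar\fp$ and $\bar\fu$, and $\pr_\tau\bar H_a\in\bar H_a+\bar\fu$.
\item[(d)] If $\pr_\tau\bar H_a=\bar H_a$, then the orbit of $\tau$ meets $\fm$.
\end{enumerate}
Assertion (c) is clear. In (d) we have $\pr_XH_a\in H_a+\fu\cap\fk$. After conjugating $X$ by $U(a)\cap K$ we get $\pr_XH_a=H_a$. Then $[X,H_a]\in\fj$ by (a), so $X\in\fm+\fj$.

\emph{Step 2: relative position of two parabolic subgroups.} All constituents of $\rho|_J$ give the same set $\XX_p$, so we replace $\rho$ by one of them. For a cocharacter $a_i$ through $y$, write $P_i,M_i,U_i$ for the intersections of $P(a_i),M(a_i),U(a_i)$ with $J$. A superscript $+$ denotes intersection with $K$.

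Choose a small $a_1$ through $y$, possibly trivial, with $\rho^{U_1}\ne0$ and $\dim M(a_1)$ minimal. Let $V_1\subset\rho^{U_1}$ be an irreducible $M_1$-submodule. Let $T$ be a maximal split torus through $y$ containing $a_1$. Now let $\chi\in\XX_p$ belong to $a_2$, and let $V_2$ be the $\chi$-eigenspace in $\rho^{U_2}$. It is stable under $P_2$. Some translate of $V_2$ is not orthogonal to $V_1$. By the Bruhat decomposition of $J/K$, we may conjugate $a_2$ into $T$ in such a way that $\rho(k)V_2\not\perp V_1$ for some $k\in K$. Thus there is a $K$-type $\tau$, with isotypic projector $e_\tau$, such that
\begin{equation}\label{pairing}
\rho(k)e_\tau V_2\not\perp e_\tau V_1\quad\text{for some }k\in K.
\end{equation}
We are free to conjugate $\tau$ by $P_1\cap P_2$.

By (c), $\pr_\tau\bar H_{a_1}$ lies in $\bar H_{a_1}+\bar\fu_1\cap\bar\fp_2$. Conjugating by $U_1\cap P_2$, we arrange that $\pr_\tau$ fixes $\bar H_{a_1}$. It then commutes with $\ad\bar H_{a_1}$, so that $\pr_\tau\bar H_{a_2}\in\bar H_{a_2}+\bar\fu_2\cap\bar\fm_1$. Conjugating by $U_2\cap M_1$, we arrange that it also fixes $\bar H_{a_2}$.

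By (d), the orbit of $\tau$ is now stable under $a_1(\Z_p^\times)a_2(\Z_p^\times)$. The prime-to-$p$ part of this group fixes a coset in the orbit, by Glauberman's lemma on coprime actions. By averaging, the orbit meets the Lie algebra of $M_{12}=M(a_1)\cap M(a_2)$. So $\tau$ has $U^+$-invariants for every parabolic subgroup $M_{12}U$ with Levi factor $M_{12}$.

\emph{Step 3: conclusion.} Let $U'\supset U(a_1)$ and $U\supset U(a_2)$ be two such unipotent radicals. The operator $e_{\bar U^+}e_{U^+}$ is non-zero on $\tau$ by Lemma \ref{iwahori}. It factors through $e_{U'^+}e_{U^+}=e_{U'^+\cap\bar U}\,e_{U^+}$. Hence $\tau^{U_1^+}\not\perp\tau^{U_2^+}$.

Write $e_\tau V_\rho=\tau\otimes\mathcal M$. By Lemma \ref{iwahori} we have $e_\tau V_i=\tau^{U_i^+}\otimes\mathcal M_i$ for subspaces $\mathcal M_i\subset\mathcal M$. These are not orthogonal, by \eqref{pairing}. So \eqref{pairing} holds with $k=1$. In other words, $e_\tau$ followed by the orthogonal projection onto $V_1$ is a non-zero map $b:V_2\to V_1$. It commutes with the stabilizer of $\tau$ in $P_1\cap P_2$.

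A non-zero vector $v\in b(V_2)$ is $M_1^+$-isotypic of type $\tau^{U_1^+}$. It is fixed by the stabilizer of $\tau$ in $U_2\cap M_1$, which by Lemma \ref{iwahori} is also the stabilizer of $\tau^{U_1^+}$. The translates of $v$ by the cosets of this stabilizer lie in distinct isotypic components. Their sum is therefore a non-zero vector fixed by $U_1(U_2\cap M_1)$. The minimality of $M(a_1)$ forces $M_{12}=M(a_1)$.

So $a_2$ is central in $M(a_1)$. Since $b$ commutes with $a_2(\Z_p^\times)$, the character $\chi$ is the composition of $a_2$ with the central character of $V_1$. The torus $T$ has boundedly many small cocharacters, and the lemma follows.
\end{proof}

\section{Estimates for the thin part}\label{thin}

From now on we fix a type $\theta=(J_x,\rho)$ and write $\Gamma=\Gamma_{J_x}$, $Y=\Gamma\backslash\GG$ and $\HH=\HH(\theta)$.

\subsection{Notation}
Fix a Euclidean norm on $\fg_\R$ and put $\abs Z_g=\norm{\Ad(g)^{-1}Z}$ for $g\in\GG$. Let $\lambda_1(g)\le\dots\le\lambda_d(g)$ be the successive minima of $\Lambda$ for this norm, and let
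\[
\alpha(g)=\prod_i\max(1,\lambda_i(g)^{-1}).
\]
Since $B$ is integral with discriminant $O(\Delta^C)$, we have $1\ll\lambda_1\lambda_d\ll\Delta^C$. There is $\eps_0>0$ such that the vectors $Z\in\Lambda$ with $\abs Z_g\le\eps_0$ generate a Lie algebra of nilpotent elements. Indeed, the traces of all products of the operators $\ad Z$ are integers of modulus less than one. Similarly, if $\gamma\in\Gamma$ and $g^{-1}\gamma g$ is close to $1$, then $\gamma$ is unipotent and $d!\log\gamma\in\Lambda$. Hence, for compact $\Omega\subset\GG$,
\begin{equation}\label{count}
\abs{\Gamma\cap g\Omega g^{-1}}\ll_\Omega\alpha(g).
\end{equation}

Let $\A^S$ be the finite adeles outside $S$. The \emph{size} of $y\in G(\A^S)$ is the least positive integer $m$ with $m\Ad(y)^{\pm1}\hat\Lambda\subset\hat\Lambda$. The points $gy\in\CC\backslash(\GG\times\hat\CC)/J_x=Y$ with $y$ of size at most $L$ are the \emph{$L$-neighbors} of $g$. There are $O(L^C)$ of them, and passing to one of them changes each $\lambda_i$ by a factor of at most $L$.

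\subsection{The cusps}

\begin{lemma}\label{parabolic}
If $H\ge\Delta^C$ and $\alpha(g)\ge H^C$, there is a proper parabolic $\Q$-subgroup $P=MU$ such that $\fp$ is spanned by elements of $\Lambda$ with $\abs Z_g\le H^{3^d}$, and $\fu$ by elements with $\abs Z_g\le1/H$.

Moreover, let $\varphi\in\HH$ be continuous and let $y$ have size at most $L$. Then the constant term $\varphi_P(gy)$ is an average, independent of $\varphi$, of values $\varphi(gyn)$ with $n\in\GG$ and $\dist(n,1)\ll L^CN/H$.
\end{lemma}

\begin{proof}
Choose $H'\in[H,H^{3^d}]$ such that no $\lambda_i$ lies in $(H',H'^3]$. Let $\fp$ be the span of the lattice vectors of length at most $H'$. It is a subalgebra, and it is proper because $\lambda_d\gg\alpha^{1/d}$. By the transference theorem, $\fp^\perp$ is spanned by lattice vectors of length $O(\Delta^CH'^{-3})$. It therefore lies in the nilradical of a complex Borel subalgebra. So $\fp$ contains this Borel subalgebra, and $\fu=\fp^\perp$.

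The function $u\mapsto\varphi(ugy)$ on $U(\R)$ is left invariant under $\exp(m(\Lambda\cap\fu))$ for an integer $m\ll L^CN$. Each term of the lower central series of $\fu$ is spanned by lattice vectors of length $O(1/H)$, namely by brackets. So the group generated by this set has a fundamental domain whose conjugate by $g^{-1}$ has diameter $O(m/H)$.
\end{proof}

We use height functions of the kind introduced in \cite{EMM,EM}. Let $d_i(g)\asymp\lambda_1\cdots\lambda_i$ be the least covolume of a subgroup of $\Lambda$ of rank $i$. For a large parameter $D$ put
\[
u_i(g)=d_i(g)^{-1}\prod_{j\le i}D^{j-d-1},\qquad u(g)=\max_{0\le i\le d}u_i(g)\ge u_0(g)=1.
\]
Then $u\le\max(1,C\alpha/D)$ and $\alpha\ll D^{d^2}u$. Suppose that $i\ge1$ and $u_i(g)\ge D^{-1/5}u(g)$. Comparing $u_i$ with $u_{i\pm1}$, we find that $i<d$ and
\begin{equation}\label{gap}
\lambda_i(g)\le D^{-1/2},\qquad\lambda_{i+1}(g)\ge D^{1/2}\lambda_i(g).
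\end{equation}
We call such an index \emph{dominant} at $g$. The span $W_i$ of the first $i$ minima is then a subalgebra of nilpotent elements. Any subgroup of rank $i$ not contained in $W_i$ has covolume $\gg D^{1/2}d_i(g)$.

Consider now a move from $g$ to $g'$ that changes all covolumes by a factor of at most $D^{1/20}$. It has the following effect.
\begin{equation}\label{move}
\parbox{0.85\textwidth}{If $i$ is dominant at $g$, then $d_i(g')$ is still attained in $W_i$. For the other $i\ge1$ we have $u_i(g')\le D^{-3/20}u(g)<u(g')$.}
\end{equation}

\begin{lemma}\label{margulis}
Let $Y_0=\{g\in Y:\lambda_1(g)\le\eps_0\}$. For every $s<1$ we have $\int_{Y_0}\alpha^s\ll_s\vol(Y_0)$.
\end{lemma}

\begin{proof}
Let $\Omega$ be a compact symmetric neighborhood of $1$, bi-invariant under a maximal compact subgroup. Let $a_t$ be a regular one-parameter split subgroup. Let $\nu_t$ be the distribution of $\omega_1a_t\omega_2$ for uniformly distributed $\omega_i\in\Omega$. For a non-trivial connected unipotent subgroup $\mathcal U$, let $w$ be a unit vector in the top exterior power of its Lie algebra, and put
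\[
\Phi_t(s)=\int\norm{\Ad(h)^{-1}w}^{-s}\,d\nu_t(h).
\]
We claim that $\Phi_t(s)\to0$ as $t\to\infty$, uniformly in $\mathcal U$, for $0<s<1$.

First let $s$ be small. The orbit of $w$ has $0$ in its closure, so $w$ has no invariant component. Project $\Ad(\omega_1)^{-1}w$ to the subspace expanded by $a_t^{-1}$. As a function of $\omega_1$, the result ranges over a compact set of non-zero elements in a finite-dimensional space of analytic functions. A small negative power of its norm is therefore uniformly integrable, and $\Phi_t(s)\ll e^{-\delta t}$.

Next let $s=1$. The number $\norm{\Ad(h)^{-1}w}^{-1}$ is comparable to the volume of $\mathcal U\cap h\Omega h^{-1}$. Let $\phi$ be the characteristic function of $\Omega^2a_t\Omega^2$, normalized in $L^2$, and let a superscript $\mathcal U$ denote integration over $\mathcal U$ on the left. Unfolding gives
\[
\Phi_t(1)\ll\norm{\mathbf 1_\Omega^{\mathcal U}*\phi}^2_{L^2(\mathcal U\backslash\GG)}.
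\]
As $\mathcal U$ is amenable, $L^2(\mathcal U\backslash\GG)$ is tempered. So convolution by $\phi$ has norm at most $\int\phi\,\Xi\ll t^C$, where $\Xi$ is Harish-Chandra's function. Thus $\Phi_t(1)\ll t^C$, and the claim follows from H\"older's inequality.

Fix $t$ with $\Phi_t(s)\le1/2d$, and then a large constant $D$. Put $v=u^s-1$. By \eqref{move}, and since dominant indices occur only on $Y_0$,
\[
\int v(gh)\,d\nu_t(h)\le\tfrac12\bigl(v(g)+\mathbf 1_{Y_0}(g)\bigr).
\]
By concavity and the invariance of the measure, $\int_Y\min(v,R)\le\int_Y\min(v/2,R)+\frac12\vol(Y_0)$ for every $R$. Hence $\int_{v\le R}v\le\vol(Y_0)$. Let $R\to\infty$, and note that $u\asymp_s\alpha$.
\end{proof}

\subsection{Short elements}
Put $\norm h=\max(\norm{\Ad h},\norm{\Ad h^{-1}})$ for $h\in\GG$. For $m$ prime to $\Delta$, let $\Sigma_m$ be the set of $\gamma\in\CC$ that fix $x_p$ for all $p\mid\Delta$ and satisfy $m\Ad(\gamma)\Lambda\subset\Lambda$. The next lemma is a quantitative form of Benjamini--Schramm convergence. The idea of combining a spectral gap with Borel density comes from \cite{ABB,Lev}.

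\begin{lemma}\label{BS}
The set of $g\in Y$ such that $\norm{g^{-1}\gamma g}\le R$ for some non-central $\gamma\in\Sigma_m$ has volume $O((mR)^C\Delta^{-\delta}\vol Y)$.
\end{lemma}

\begin{proof}
Normalize the volume of $Y$ to be one, and let $\eta>0$ be the volume of this set.

\emph{Expansion.} Since $G$ is isotropic, there is a non-trivial $\Q$-homomorphism $\SL(2)\to G$. Over $\R$ there are finitely many of these up to conjugacy. By \cite{BuS}, the restriction of $L^2_0(Y)$ to $\SL(2,\R)$ is weakly contained in the congruence spectrum of $\SL(2)$ over $\Q$. It has no invariant vectors, by Moore's theorem. Selberg's $3/16$ theorem thus gives a spectral gap depending only on $\GG$. Consequently, for fixed $\kappa>0$, the translates of a set of volume $\eta$ by the elements of norm at most $C_\kappa\eta^{-C}$ cover volume at least $1-\kappa$.

\emph{Invariant subalgebras.} Let $\fB=\End_F(\fg)\otimes\R$, the span of $\Ad\GG$. An invariant subalgebra of the endomorphism algebra of a simple complex Lie algebra is scalar or is everything. Indeed, by irreducibility and connectedness it is simple, and the adjoint representation is not a non-trivial tensor product. It follows that a $\GG$-invariant unital subalgebra of $\fB$ is the sum of an ideal and a central subalgebra. Semisimple subalgebras are rigid up to conjugation by $\fB^\times$, so the invariant ones are isolated. The non-invariant unital subalgebras therefore form a compact set $\mathcal V$.

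By Furstenberg's lemma, an invariant probability measure on a Grassmannian is carried by fixed points. So $\mathcal V$ carries none. By the Hahn--Banach theorem there are finitely many $f_i\in C(\mathcal V)$ and $h_i\in\GG$ with
\begin{equation}\label{coboundary}
\sum_i\bigl(f_i(\fA)-f_i(h_i^{-1}\fA h_i)\bigr)\ge1,\qquad\fA\in\mathcal V.
\end{equation}
Extend the $f_i$ by zero to the invariant subalgebras.

\emph{Growth.} Let $\fA(g,R)\subset\fB$ be the unital algebra generated by the elements $\Ad(g^{-1}\gamma g)$ with $\gamma\in\Sigma_m$ and $\norm{g^{-1}\gamma g}\le R$. Its conjugate by $g$ is defined over $\Q$, and $\End_F(\fg)$ is simple. Also, a non-trivial automorphism of $\fg$ is not an $F$-scalar. Hence $\fA(g,R)\in\mathcal V$ unless it is $\R$ or $\fB$.

Let $E_j(R)$ be the set where $\dim\fA(g,R)\ge j$. Suppose that $2\le j<\dim\fB$ and $\vol E_j(R)\ge1-\kappa$, with $\kappa$ a small constant. We claim that $\vol E_{j+1}(CR)>\kappa$. Otherwise, outside a set of volume $O(\kappa)$, we have
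\[
\fA(gh_i,R)=h_i^{-1}\fA(g,R)h_i\in\mathcal V\quad\text{for all }i.
\]
This contradicts \eqref{coboundary}, because $f_i(\fA(g,R))-f_i(\fA(gh_i,R))$ has integral zero. Starting from $E_2(R)$, and alternating this claim with expansion, we find $g$ with $\fA(g,R')=\fB$ for some $R'\ll R\eta^{-C}$.

\emph{The discriminant.} We get a basis $A_i$ of $\End_F(\fg)$ over $\Q$ consisting of products of boundedly many of the corresponding $\Ad\gamma$. The non-zero rational number $\det(\tr A_iA_j)$ is $O(R'^C)$, and its denominator divides $m^C$. Let $p\ge p_0$ divide $\Delta$. The $A_i$ lie in the order $\mathcal E=\{\norm A_{x_p}\le1\}$ of $\End_F(\fg)\otimes\Q_p$. Since $x_p$ is not hyperspecial, the elements of norm less than one give a non-zero nilpotent ideal of $\mathcal E/p\mathcal E$. So the trace form is degenerate modulo $p$, and $p$ divides the determinant. Thus $\Delta\ll(mR/\eta)^C$.
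\end{proof}

\section{The geometric limit property}\label{geometric}

The spherical Hecke algebra of $G(\A^S)$ is fixed by conjugation by $J_x$, so it acts on $\HH$. We say that an element $T$ has size at most $L$ if $\abs T\le L$ and $T$ is supported on elements of size at most $L$. Its $L^2$-norm is denoted by $\norm T$.

Let $f\in C_c^\infty(\GG)$ be supported in a fixed compact set, on which implied constants may depend, and let $\Sob(f)$ be its $C^1$-norm. Write $\mathsf R$ for the action on $\HH$. Let $k_{f\otimes T}(g)$ be the squared Hilbert--Schmidt norm of the operator
\[
\HH\to V_\rho,\qquad\varphi\mapsto\mathsf R(f\otimes T)\varphi(g).
\]
This is the trace of the kernel of $\mathsf R(f\otimes T)\mathsf R(f\otimes T)^*$ at $(g,g)$. Thus
\begin{equation}\label{kernel}
k_{f\otimes T}(g)=\sum_\gamma(f*f^*)(g^{-1}\gamma g)\,(T*T^*)(y_\gamma)\,\tr\rho(j_\gamma),
\end{equation}
where $\gamma$ runs over the elements of $\CC$ of the form $y_\gamma j_\gamma$ with $y_\gamma\in G(\A^S)$ and $j_\gamma\in J_x$. The center contributes the constant
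\[
k^0_{f\otimes T}=I(\theta;f*f^*)\norm T^2/\vol Y.
\]

\begin{proposition}\label{geom}
There is $\delta>0$ such that for all $T$ of size at most $L$, all $H\ge1$ and all $\eps>0$ we have
\[
\int_{\alpha\le H}\abs{k_{f\otimes T}(g)-k^0_{f\otimes T}}\,dg\ll_\eps\vol(\theta)\,\Sob(f)^2L^CH^\eps Q^{-\delta}.
\]
\end{proposition}

When $\Delta$ is large this will follow from Lemma \ref{BS}. Otherwise we need a character bound, as in \cite{Fra}; compare also \cite{FL1}.

\subsection{A character bound}
Let $j\in J_x$ act on $\fg_p$, for all $p\in S$, as a non-central element $\gamma\in\CC$. Let $i_p\ge0$ be the least integer such that $\Ad\gamma-1$ has norm at least $p^{-i_p}$ on each $\fg_v$, $v\mid p$. Put $c(\gamma)=\prod_{p\in S}p^{i_p}$.

\begin{lemma}\label{character}
We have $\abs{\tr\rho(j)}\ll(\Delta c(\gamma))^CN^{-\delta}\dim\rho$.
\end{lemma}

\begin{proof}
Average $\rho(kjk^{-1})$ over $k\in\prod J_p$ and apply the Cauchy--Schwarz inequality to the trace. This gives
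\[
\frac{\abs{\tr\rho(j)}^2}{(\dim\rho)^2}\le\int\frac{\tr\rho(j^{-1}kjk^{-1})}{\dim\rho}\,dk .
\]
The right side is the average, over the constituents $\bigotimes\rho_p$ of $\rho$, of the product of the corresponding local integrals $b_p$. We have $b_p=0$ unless $\gamma$ fixes the class of $\rho_p$. In that case $b_p=\abs{\tr\iota}^2/(\dim\rho_p)^2$ for a unitary intertwiner $\iota$. Put $\varepsilon_p=1$ if $p\mid\Delta$, and $\varepsilon_p=0$ otherwise. Since $\prod_{p\mid N}C\ll_\eps N^\eps$, it suffices to prove that
\[
b_p\ll p^{-\delta n+C(i_p+\varepsilon_p)}\qquad\text{for }n=n_p\ge1.
\]

For $n=1$ we may assume that $i_p=\varepsilon_p=0$. Then $\rho_p$ is a non-trivial representation of a product of finite quasi-simple groups of Lie type, on each of which $\gamma$ acts non-trivially. Outside a set of $k$ of measure $O(1/p)$, the commutator is non-central in each factor. The character ratio at such an element is $O(p^{-1/2})$ by Gluck's theorem \cite{Glu}.

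Let $n\ge2$ and $l=\lfloor n/2\rfloor$. On the abelian group $J_p(n-l)/J_p(n)$, the representation $\rho_p$ is a multiple of an orbit of characters. These are given by primitive vectors $X$ of the dual lattice of $\Lambda_p$, modulo $p^l$. The operator $\iota$ permutes the eigenspaces. So $b_p$ is at most the probability that
\[
(\Ad\gamma-1)\Ad(k)X\equiv0\pmod{p^l}.
\]

There are nilpotent elements $Z_i$, at most $d$ in number, with $\exp(\Z_pZ_i)\subset J_p$, such that the monomials of bounded degree in the $\ad Z_i$ span a module containing $p^{C\varepsilon_p}\End_{\fo_F}(\Lambda_p)$. Namely, take $m_0$ times a basis of the intersections of $\Lambda_p$ with the relative root spaces for an apartment through $x_p$. These spaces generate $\fg_p$, since each $\fg_v$ is isotropic. For $\varepsilon_p=0$ the assertion follows from Burnside's theorem modulo $p$. For the other $p\ge p_0$, use that $\Lambda_p$ agrees with a Chevalley lattice up to $p^C$ over a tame splitting field. For $p<p_0$ there are finitely many cases.

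Replace $k$ by $k(t)k$, where $k(t)=\prod_r\exp(t_rZ_{i_r})$ is a sufficiently long product and the $t_r$ are uniform in $\Z_p$. For fixed $k$, the expression $(\Ad\gamma-1)\Ad(k(t)k)X$ is a polynomial of bounded degree in boundedly many variables. By the last paragraph it has a coefficient of norm at least $p^{-i_p-C\varepsilon_p}$. Such a polynomial is smaller than $\eta$ times its largest coefficient on a set of measure $O(\eta^\delta)$, uniformly in $p$. (In one variable, factor it; then use induction.) The required bound follows.
\end{proof}

\subsection{Proof of Proposition \ref{geom}}
We may assume that $\Sob(f)=1$. Let $K(g)$ be the operator $\varphi\mapsto\mathsf R(f)\varphi(g)$. By \eqref{count} and the mean value theorem, for bounded $n\in\GG$ we have
\begin{equation}\label{lipschitz}
\norm{K(g)}\ll\alpha(g)^{1/2},\qquad\norm{K(gn)-K(g)}\ll\dist(n,1)\,\alpha(g)^{1/2}.
\end{equation}
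Moreover $k_{f\otimes T}(g)\ll L^C\max k_f(g')$, where $g'$ runs over the $L$-neighbors of $g$. In particular $k_{f\otimes T}\ll L^C\alpha\dim\rho$. Let $\eps_1$ be a small constant, and let $\eps_2$ be small in terms of $\eps_1$.

Suppose first that $\Delta\ge N^{\eps_2}$. The elements in \eqref{kernel} lie in the sets $\Sigma_m$ with $m\le L^2$. By Lemma \ref{BS} there is a set $E\supset Y_0$ of volume $O(L^C\Delta^{-\delta}\vol Y)$ outside which only the center contributes. By Lemma \ref{margulis},
\[
\int_{E\cap\{\alpha\le H\}}\alpha\le H^\eps\int_E\alpha^{1-\eps}\ll_\eps H^\eps\vol E.
\]
This proves the proposition in this case.

Now suppose that $\Delta<N^{\eps_2}$. We need to bound $c(\gamma)$. If a non-zero element $A$ of an $\fo_F$-lattice is divisible by an ideal $\mathfrak a$, then Minkowski's theorem gives $\beta\in F^\times$ such that $\beta A$ lies in the lattice and all conjugates of $\beta$ are $O(\Delta^C\mathrm N(\mathfrak a)^{-1/[F:\Q]})$.

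Apply this to $A=m(\Ad\gamma-1)\in\End_{\fo_F}(\Lambda)$, for a non-central $\gamma$ in \eqref{kernel}. A non-zero endomorphism of $\Lambda$ has norm at least $\lambda_1/\lambda_d$ at $g$. Hence $c(\gamma)\ll(L\Delta\alpha(g))^C$. The number of terms in \eqref{kernel} satisfies the same bound. So Lemma \ref{character} gives the required estimate on the set $\alpha\le Q^{\eps_1}$.

Next let $g\in Y_0$, let $Z$ be a shortest vector, and put $\gamma=\exp(m_0Z)\in\Gamma$. Minkowski's argument applied to $Z$ shows that $c(\gamma^i)\ll(\Delta i)^C$. Let $1\le l\le1/\lambda_1(g)$. We have $\rho(\gamma^i)K(g)=K(\gamma^ig)$, so \eqref{lipschitz} gives
\[
K(g)=\frac1l\sum_{0\le i<l}\rho(\gamma^i)K(g)+O\bigl(l\lambda_1\alpha^{1/2}\bigr)
\]
in operator norm. Taking Hilbert--Schmidt norms and using Lemma \ref{character}, we get
\[
k_f(g)\ll\alpha(g)\dim\rho\,\bigl(l^{-1}+(\Delta l)^CN^{-\delta}+l^2\lambda_1^2\bigr).
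\]
Take $l\asymp Q^{\eps_2}$. It follows that $k_f\ll Q^{-\delta}\alpha\dim\rho$ wherever $\alpha\ge Q^{\eps_1/2}$. Hence $k_{f\otimes T}\ll L^CQ^{-\delta}\alpha\dim\rho$ wherever $\alpha>Q^{\eps_1}$. The same bound holds there for $k^0_{f\otimes T}$. Integrating by means of Lemma \ref{margulis} completes the proof. \qed

\section{The spectral limit property}\label{spectral}

Assume now that $\theta$ is reduced. Let $L=Q^{\eps_3}$, where $\eps_3$ is a small constant.

\subsection{Amplifiers}
For each proper standard parabolic $\Q$-subgroup $P=MU$, fix a small cocharacter $a$ with $P=P(a)$. Consider a non-zero $V_\rho$-valued automorphic form $\phi$ on $U(\A)M(\Q)\backslash G(\A)$ with the following properties. It transforms by $\rho$ under $\prod J_p$, it is an eigenfunction of the spherical Hecke algebra, and
\begin{equation}\label{exponent}
\phi(a(t)g)=\omega(t)\,\delta_P(a(t))^{1/2}\phi(g),\qquad t\in\A^\times,
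\end{equation}
for a quasi-character $\omega$ of $\Q^\times\backslash\A^\times$. Write $\omega_\infty(t)=t^\lambda$ for $t>0$, and let $\chi$ be the restriction of $\omega$ to $\hat\Z^\times$. We then say that the Hecke eigenvalues of $\phi$ have \emph{parameter} $(P,\chi,\lambda)$.

Choose $g$ with $\phi(g)\ne0$. Multiplying $g$ on the left by an element of $U(\Q_p)$, we may assume that $g_p^{-1}ag_p$ passes through $x_p$. The vector $\phi(g)$ then shows that $\chi_p^{-1}\in\XX_p(\theta)$. So the number of pairs $(P,\chi)$ that occur is
\begin{equation}\label{few}
O\bigl(C_0^{\abs S}\bigr)=O_\eps(Q^\eps).
\end{equation}
This is the only place where we use that $\theta$ is reduced.

\begin{lemma}\label{amplifier}
There is a constant $\eta>0$ with the following property. For each $(P,\chi)$ there are Hecke operators $A_\zeta=A_{P,\chi,\zeta}$, defined for $\abs{\operatorname{Re}\zeta}\le2\eta$, of size $O(L^C)$ and with $\norm{A_\zeta}^2\ll L^{-1/2}$. On a unitary system of eigenvalues with parameter $(P,\chi,\lambda)$, where $\abs{\operatorname{Re}\lambda}\le\eta$, the eigenvalue of $A_\zeta$ has modulus at least $1/2$ for a set of $\zeta$ in the disc $\abs{\zeta-\lambda}\le\eta$ of area $\gg1/\log L$.
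\end{lemma}

\begin{proof}
For $p\notin S$ identify the spherical Hecke algebra with $\C[X_*]^W$ by the Satake isomorphism. Here $X_*$ is the cocharacter lattice of a maximal split torus over $\Q_p$, and $W$ is its Weyl group. The basis element $e^b$ corresponds to $b(p^{-1})$. For $z\in\C^\times$ put
\[
\Psi_z=\prod_{b\in Wa}(e^b-z).
\]
It is a multiple of $e^a-z$ in the Hecke algebra of $M$. So by \eqref{exponent} it annihilates $\phi$ when $z=\omega_p(p^{-1})=\chi(p)p^\lambda$.

For a generic dominant ordering, $\Psi_z$ has a unique highest weight $\mu$, with coefficient $(-z)^k$ for some bounded $k$. Let $\tau_\mu$ be the characteristic function of the corresponding double coset, and let $c_\mu\asymp\vol(\tau_\mu)^{1/2}$ be the leading coefficient of its Satake transform. Put
\[
T_p(z)=1-(-z)^{-k}\,c_\mu\vol(\tau_\mu)^{-1}\,\Psi_z*\tau_\mu^*.
\]
This function vanishes at the identity. By the Plancherel theorem, $\norm{T_p(z)}\ll\max(\abs z,\abs z^{-1})^C$.

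Let $A_\zeta$ be the average of $T_p(\chi(p)p^\zeta)$ over the primes $p\le L$ outside $S$. There are $\gg L/\log L$ terms and they are orthogonal. This gives the norm bound if $\eta$ is small. The eigenvalue of $A_\zeta$ is holomorphic in $\zeta$, is $O(L^C)$, and equals $1$ at $\zeta=\lambda$. The last assertion follows because the logarithm of its modulus is subharmonic.
\end{proof}

\subsection{The continuous spectrum}
Restricting to the three parts of $\HH$, write $k_f=k_f^{\mathrm{cusp}}+k_f^{\mathrm{res}}+k_f^{\mathrm{cont}}$.

\begin{proposition}\label{cont}
For each fixed $C_1$ we have $\int_{\alpha\le Q^{C_1}}k_f^{\mathrm{cont}}\ll_{f,C_1}\vol(\theta)Q^{-\delta}$.
\end{proposition}

\begin{proof}
By Langlands's decomposition \cite[Ch.~VI]{MW}, the continuous spectrum is a direct integral of representations unitarily induced from the discrete spectra of proper Levi subgroups. The inducing data provide functions $\phi$ as above, with $\operatorname{Re}\lambda=0$.

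For $R=1,2,4,\dots$ let $\Pi_R$ be the projector onto the part of the continuous spectrum where the norm of the infinitesimal character lies in $[R-1,2R-1)$. There $\lambda\ll R$. By Lemma \ref{amplifier} we have the operator inequality
\[
\Pi_R\ll\log L\sum_{P,\chi}\int_{\abs{\operatorname{Re}\zeta}\le\eta,\ \abs\zeta\le CR}\mathsf R(A_{P,\chi,\zeta})\mathsf R(A_{P,\chi,\zeta})^*\,d^2\zeta .
\]
So the contribution of $\Pi_R$ to $k_f$ is bounded by the corresponding integral of $k_{f\otimes A_\zeta}$. By Proposition \ref{geom} and \eqref{few}, its integral over $\alpha\le Q^{C_1}$ is
\[
\ll_\eps R\,\Sob(f)^2\vol(\theta)\,Q^\eps\bigl(L^{-1/2}+L^CQ^{-\delta}\bigr).
\]
Applying this to $zf$, for suitable $z$ in the center of the enveloping algebra, we gain any power of $R$. Now sum over $R$, with $\eps_3$ small and $\eps$ much smaller.
\end{proof}

\subsection{The residual spectrum}
Let $\mathcal D=1-\sum Z_i^2$, for an orthonormal basis of $\fg_\R$ adapted to a Cartan decomposition. Let $V(R)$ be the part of the residual spectrum of $\HH$ on which $\mathcal D\le R^2$.

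\begin{proposition}\label{res}
We have $\dim V(R)\ll R^C\vol(\theta)Q^{-\delta}$ for all $R\ge1$.
\end{proposition}

\begin{proof}
We use constants $\kappa$, $C_2$, $\eps_3$ and $C_3$, chosen in this order and before $Q_0$. Choose a prime $q\notin S$ with $L^{C_2}\le q\le2L^{C_2}$. Let $u$ be the height function of \S\ref{thin} with $D=(QR)^{C_3}$.

\emph{Step 1: reduction.} Let $X_*$ and $W$ now refer to the prime $q$, and identify $X_*\otimes\R$ with its dual by the Killing form. The non-zero weights of the exterior algebra of $\fg$ define a hyperplane arrangement. Fix a bounded cocharacter in each open chamber.

Decompose the residual spectrum into irreducible representations $\pi$ of $\GG$ on which the Hecke algebra acts by scalars. For each $\pi$ choose a Satake parameter $t:X_*\to\C^\times$ at $q$, and write $\abs{t(b)}=q^{\langle\nu,b\rangle}$. Let $\mu$ be the cocharacter of a chamber whose closure contains $\nu$. Then $\langle\nu,\mu\rangle\gg\norm\nu$. Define an operator $E$ by letting it act on $\pi$ as the scalar $t(\mu)$, which has modulus at least one.

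Let $A$ be $1$ or one of the amplifiers, and let $\beta\ge1/2$. Let $V$ be the sum of the spaces $\pi\cap V(R)$ over finitely many $\pi$ that have the same $\mu$ and on which $EA$ has modulus at least $\beta$. We shall prove that
\begin{equation}\label{claim}
\dim V\ll\beta^{-2}R^C\vol(\theta)\bigl(\norm A^2+Q^{-\delta}\bigr).
\end{equation}
This suffices. Indeed, each $\pi$ meeting $V(R)$ has a non-zero constant term. It therefore has a parameter $(P,\chi,\lambda)$ with $\lambda\ll R$ and $\operatorname{Re}\lambda\ll\norm\nu$. For those $\pi$ with $\abs{\operatorname{Re}\lambda}>\eta$, take $A=1$ and $\beta=q^\delta$. For the others take $A=A_{P,\chi,\zeta}$ and $\beta=1/2$, integrate over $\zeta$, and use Lemma \ref{amplifier} and \eqref{few}.

\emph{Step 2: two relations.} Put $r=\abs W^2$. The polynomial $\prod_{b\in W\mu}(X-e^b)$ annihilates $E$. Division by it gives, on $V$,
\begin{equation}\label{global}
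E^{r+i}=\sum_{0\le j<r}\mathsf R(T_{ij})E^j,\qquad0\le i<r,
\end{equation}
with spherical functions $T_{ij}$ at $q$ of size $O(q^C)$ and with $\norm{T_{ij}}\ll1$.

In the cusps there is a better relation. Let $u(g)>D$. Apply Lemma \ref{parabolic} with $H$ a small fixed power of $D$, to obtain $P=P_g$. By \eqref{gap} we have $[\fp,W_l]\subset W_l$ for every index $l$ that is dominant at $g$. Let $\xi_l$ be the determinant of the action of $P$ on $W_l$. It is the weight of a $P$-stable line in $\wedge^l\fg$, so it is dominant. It is non-zero because $W_l$ is not an ideal.

Choose the Levi factor $M$ of $P$ over $\Q_q$, and the split torus, through $x_q$. Let $\varphi\in\pi\cap V$. The function $m\mapsto\delta_P(m)^{-1/2}\varphi_P(gm)$ generates a module of dimension at most $\abs W$ under the spherical Hecke algebra of $M(\Q_q)$. The eigenvalues on this module are conjugates $wt$, whose restrictions to the $\Q$-split center come from exponents of $\varphi$ along $P$. Since $\varphi$ is square-integrable, Langlands's criterion \cite[I.4.11]{MW} gives $\langle w\nu,\xi_l\rangle<0$ for these $w$ and all $l$. By the choice of $\mu$, it follows that $w\mu$ lies in the set
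\[
\mathcal W=\{b\in W\mu:\langle b,\xi_l\rangle<0\text{ for all dominant indices }l\}.
\]
This set is stable under the Weyl group of $M$ and does not depend on $\pi$. Hence $\prod_{b\in\mathcal W}(E-e^b)^{\abs W}$ annihilates the normalized constant terms of all $\varphi\in V$.

Divide $X^{r+i}$ by this polynomial. The coefficients of the remainder are homogeneous of positive degree in the $e^b$ with $b\in\mathcal W$. So we obtain
\begin{equation}\label{cusprel}
(E^{r+i}\varphi)_P(g)=\sum_{0\le j<r}\sum_mc_{ij}(g,m)\,(E^j\varphi)_P(gm),\qquad\varphi\in V.
\end{equation}
Here $c_{ij}\ll q^C$, and $m\in M(\Q_q)$ runs over $O(q^C)$ elements of size $O(q^C)$ with $\abs{\xi_l(m)}_q\le1/q$ for all $l$. Passing from $g$ to $gm$ multiplies the covolume of the lattice in $W_l$ by $\abs{\xi_l(m)}_q^{-1}$. So \eqref{move} gives
\begin{equation}\label{inward}
u(gm)\le u(g)/q .
\end{equation}

\emph{Step 3: an operator on a weighted space.} Let $h\ge0$ be a bump function on $\GG$ of integral one, supported within distance $\delta/R$ of $1$, and invariant under conjugation by the maximal compact subgroup. Then $\mathsf R(h)$ preserves $V$, and $\norm{\mathsf R(h)-1}\le1/2$ there. The operator
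\[
\mathsf B=E^r\,\mathsf R(h\otimes A)
\]
on $V$ has all its eigenvalues of modulus at least $\beta/2$.

Let $\HH_\kappa$ be the completion of $\HH$ for the norm $\norm{u^{-\kappa}\varphi}_2$. Embed $V$ in $\HH_\kappa^r$ by $\varphi\mapsto(E^j\varphi)_{0\le j<r}$. For any $\Phi=(\varphi_j)\in\HH_\kappa^r$ put
\[
\phi_j=\mathsf R(h\otimes A)\varphi_j,\qquad\phi'_i=\sum_j\mathsf R(T_{ij})\phi_j .
\]
Choose $P_g$ measurably for $g$ in a fundamental domain, and define
\begin{align*}
(\mathsf B_0\Phi)_i(g)&=\mathbf 1_{u(g)\le D}\ \phi'_i(g),\\
(\mathsf B_1\Phi)_i(g)&=\mathbf 1_{u(g)>D}\ \bigl(\phi'_i(g)-(\phi'_i)_{P_g}(g)\bigr),\\
(\mathsf B_2\Phi)_i(g)&=\mathbf 1_{u(g)>D}\ \sum_{j,m}c_{ij}(g,m)\,(\phi_j)_{P_g}(gm).
\end{align*}
By \eqref{global} and \eqref{cusprel}, the sum $\mathsf B_0+\mathsf B_1+\mathsf B_2$ restricts to $\mathsf B$ on $V$.

There is $h^+\ge0$, of bounded support and bounded integral, such that for $\dist(n,1)\le1/R$ we have $h(n^{-1}\cdot)\le h^+$ and $\abs{h(n^{-1}\cdot)-h}\le R\dist(n,1)h^+$. Summation over the $L'$-neighbors has norm $O(L'^{C(1+\kappa)})$ on the weighted space. Lemma \ref{parabolic} and \eqref{inward} therefore give
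\[
\norm{\mathsf B_1}\ll(qL)^{C(1+\kappa)}RN/H,\qquad\norm{\mathsf B_2}\ll q^{C-\kappa}L^{C(1+\kappa)}.
\]
Take $\kappa=C+1$, then $C_2$ large, and later $C_3$ large. We obtain $\norm{\mathsf B_1+\mathsf B_2}\le1/8\le\beta/4$.

\emph{Step 4: counting.} Choose a basis of $V$ that is orthonormal in $\HH_\kappa^r$ and in which $\mathsf B$ is triangular. The diagonal matrix coefficients of $\mathsf B_0$ in this basis have modulus at least $\beta/4$. Hence
\[
\dim V\le16\beta^{-2}\norm{\mathsf B_0}_{\mathrm{HS}}^2 .
\]
If $\alpha(g)\le D^{1/2}$, then $u=1$ at $g$ and at all points that enter $(\mathsf B_0\Phi)(g)$. Elsewhere the ratio of the weights is $O((qL)^{C\kappa})$. Writing $k_{ij}=k_{h\otimes AT_{ij}}$, we get
\[
\norm{\mathsf B_0}_{\mathrm{HS}}^2\ll\sum_{i,j}\Bigl(\int_{\alpha\le D^{1/2}}k_{ij}+(qL)^{C\kappa}\int_{D^{1/2}<\alpha\le D^C}k_{ij}\Bigr).
\]
The second domain has volume $O(D^{-1/4}\vol Y)$ by Lemma \ref{margulis}. We have $\Sob(h)\ll R^C$ and $\norm{AT_{ij}}\ll\norm A$. Proposition \ref{geom} now gives \eqref{claim}, provided that $\eps_3$ is small.
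\end{proof}

\subsection{Proof of Theorem \ref{types}}
By the Dixmier--Malliavin theorem and polarization we may assume that $h=f*f^*$. The traces on the cuspidal and residual parts are then $\int_Yk_f^{\mathrm{cusp}}$ and $\int_Yk_f^{\mathrm{res}}$.

On the part of $\HH$ where $\mathcal D\ge R^2$, the norm of $\mathsf R(f)$ is $O_{f,k}(R^{-k})$ for every $k$. So Proposition \ref{res} gives
\[
\int_Yk_f^{\mathrm{res}}\ll_f\vol(\theta)Q^{-\delta}.
\]
Together with Propositions \ref{geom} and \ref{cont}, this shows that for each fixed $C_1\ge1$
\[
\int_{\alpha\le Q^{C_1}}k_f^{\mathrm{cusp}}=I(\theta;h)+O_f\bigl(\vol(\theta)Q^{-\delta}\bigr).
\]
Here we also used that the set $\alpha>Q$ has volume $O(Q^{-1/2}\vol Y)$.

It remains to treat the set $\alpha>Q^{C_1}$. If $C_1$ is large, Lemma \ref{parabolic} applies there with $H=\alpha(g)^{c_1}$, for a constant $c_1>0$ independent of $C_1$. The constant terms of cuspidal functions vanish. So \eqref{lipschitz} gives
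\[
k_f^{\mathrm{cusp}}(g)\ll_fN^2\alpha(g)^{1-2c_1}\dim\rho\le Q^{2-c_1C_1}\alpha(g)^{1-c_1}\dim\rho .
\]
By Lemma \ref{margulis}, the integral of the right side is $O(\vol(\theta)Q^{-1})$ once $C_1\ge3/c_1$. This proves Theorem \ref{types}, and with it Theorem \ref{main}. \qed

\begin{thebibliography}{GLMS}

\bibitem[ABB]{ABB} M.~Abert, N.~Bergeron, I.~Biringer, T.~Gelander, N.~Nikolov, J.~Raimbault and I.~Samet, \emph{On the growth of $L^2$-invariants for sequences of lattices in Lie groups}, Ann. of Math. \textbf{185} (2017).

\bibitem[Bor]{Bor} A.~Borel, \emph{Density and maximality of arithmetic subgroups}, J. Reine Angew. Math. \textbf{224} (1966).

\bibitem[BP]{BP} A.~Borel and G.~Prasad, \emph{Finiteness theorems for discrete subgroups of bounded covolume in semi-simple groups}, Publ. Math. IH\'ES \textbf{69} (1989).

\bibitem[BoS]{BoS} M.~Boyarchenko and M.~Sabitova, \emph{The orbit method for profinite groups and a $p$-adic analogue of Brown's theorem}, Israel J. Math. \textbf{165} (2008).

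\bibitem[BuS]{BuS} M.~Burger and P.~Sarnak, \emph{Ramanujan duals II}, Invent. Math. \textbf{106} (1991).

\bibitem[CMO]{CMO} T.~Crisp, E.~Meir and U.~Onn, \emph{A variant of Harish-Chandra functors}, J. Inst. Math. Jussieu \textbf{18} (2019).

\bibitem[DW]{DW} D.~DeGeorge and N.~Wallach, \emph{Limit formulas for multiplicities in $L^2(\Gamma\backslash G)$}, Ann. of Math. \textbf{107} (1978).

\bibitem[DH]{DH} A.~Deitmar and W.~Hoffmann, \emph{On limit multiplicities for spaces of automorphic forms}, Canad. J. Math. \textbf{51} (1999).

\bibitem[Del]{Del} P.~Delorme, \emph{Formules limites et formules asymptotiques pour les multiplicit\'es dans $L^2(G/\Gamma)$}, Duke Math. J. \textbf{53} (1986).

\bibitem[EM]{EM} A.~Eskin and G.~Margulis, \emph{Recurrence properties of random walks on finite volume homogeneous manifolds}, in: Random walks and geometry, de Gruyter, 2004.

\bibitem[EMM]{EMM} A.~Eskin, G.~Margulis and S.~Mozes, \emph{Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture}, Ann. of Math. \textbf{147} (1998).

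\bibitem[FS]{FS} F.~Faure and J.~Sj\"ostrand, \emph{Upper bound on the density of Ruelle resonances for Anosov flows}, Comm. Math. Phys. \textbf{308} (2011).

\bibitem[FL1]{FL1} T.~Finis and E.~Lapid, \emph{An approximation principle for congruence subgroups II: application to the limit multiplicity problem}, Math. Z. \textbf{289} (2018); arXiv:1504.04795.

\bibitem[FL2]{FL2} T.~Finis and E.~Lapid, \emph{On the analytic properties of intertwining operators I: global normalizing factors}, arXiv:1603.05475.

\bibitem[FL3]{FL3} T.~Finis and E.~Lapid, \emph{On the analytic properties of intertwining operators II: local degree bounds and limit multiplicities}, arXiv:1705.08191.

\bibitem[FLM]{FLM} T.~Finis, E.~Lapid and W.~M\"uller, \emph{Limit multiplicities for principal congruence subgroups of $\GL(n)$ and $\SL(n)$}, J. Inst. Math. Jussieu \textbf{14} (2015); arXiv:1208.2257.

\bibitem[Fra]{Fra} M.~Fraczyk, \emph{Strong limit multiplicity for arithmetic hyperbolic surfaces and $3$-manifolds}, Invent. Math. \textbf{224} (2021).

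\bibitem[FHR]{FHR} M.~Fraczyk, S.~Hurtado and J.~Raimbault, \emph{Benjamini--Schramm convergence of arithmetic locally symmetric spaces}, arXiv:2602.01784.

\bibitem[GLMS]{GLMS} I.~Glazer, E.~Lapid, Z.~Mao and M.~Shusterman, \emph{Linear support bounds for supercuspidal matrix coefficients of $p$-adic groups}, arXiv:2611.27688.

\bibitem[Glu]{Glu} D.~Gluck, \emph{Sharper character value estimates for groups of Lie type}, J. Algebra \textbf{174} (1995).

\bibitem[GS]{GS} J.~Gonz\'alez-S\'anchez, \emph{Kirillov's orbit method for $p$-groups and pro-$p$ groups}, Comm. Algebra \textbf{37} (2009).

\bibitem[HC]{HC} Harish-Chandra, \emph{Admissible invariant distributions on reductive $p$-adic groups}, Amer. Math. Soc., 1999.

\bibitem[IS]{IS} H.~Iwaniec and P.~Sarnak, \emph{$L^\infty$ norms of eigenfunctions of arithmetic surfaces}, Ann. of Math. \textbf{141} (1995).

\bibitem[Lan]{Lan} E.~Landvogt, \emph{Some functorial properties of the Bruhat--Tits building}, J. Reine Angew. Math. \textbf{518} (2000).

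\bibitem[LP]{LP} P.~Lax and R.~Phillips, \emph{Scattering theory for automorphic functions}, Princeton Univ. Press, 1976.

\bibitem[Lev]{Lev} A.~Levit, \emph{On Benjamini--Schramm limits of congruence subgroups}, arXiv:1705.04200.

\bibitem[LV]{LV} E.~Lindenstrauss and A.~Venkatesh, \emph{Existence and Weyl's law for spherical cusp forms}, Geom. Funct. Anal. \textbf{17} (2007).

\bibitem[Mat]{Mat} J.~Matz, \emph{Limit multiplicities for $\SL_2(\mathcal O_F)$ in $\SL_2(\R^{r_1}\oplus\C^{r_2})$}, arXiv:1702.06170.

\bibitem[MW]{MW} C.~M\oe glin and J.-L.~Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge Univ. Press, 1995.

\bibitem[MP]{MP} A.~Moy and G.~Prasad, \emph{Unrefined minimal $K$-types for $p$-adic groups}, Invent. Math. \textbf{116} (1994).

\bibitem[Pra]{Pra} G.~Prasad, \emph{Galois-fixed points in the Bruhat--Tits building of a reductive group}, Bull. Soc. Math. France \textbf{129} (2001).

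\bibitem[PR]{PR} G.~Prasad and A.~Rapinchuk, \emph{Computation of the metaplectic kernel}, Publ. Math. IH\'ES \textbf{84} (1996).

\bibitem[Rag]{Rag} M.~S.~Raghunathan, \emph{On the congruence subgroup problem}, Publ. Math. IH\'ES \textbf{46} (1976); part II, Invent. Math. \textbf{85} (1986).

\bibitem[Rai]{Rai} J.~Raimbault, \emph{On the convergence of arithmetic orbifolds}, arXiv:1311.5375.

\bibitem[Sau]{Sau} F.~Sauvageot, \emph{Principe de densit\'e pour les groupes r\'eductifs}, Compositio Math. \textbf{108} (1997).

\bibitem[Sav]{Sav} G.~Savin, \emph{Limit multiplicities of cusp forms}, Invent. Math. \textbf{95} (1989).

\end{thebibliography}

\end{document}
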